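\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\bff{\mathbf f}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\fz{\mathfrak z}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\weak{\rightharpoonup}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\setcounter{tocdepth}{1}

\title[Oscillatory integrals and nilpotent resonances]
{On Multilinear Oscillatory Integrals \\ and Nilpotent Resonances}
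\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An inverse theorem is proved for the functionals $\int\eta\prod_j(f_j\circ\varphi_j)$, with any number of bounded measurable functions $f_j$ and arbitrary pairwise transverse real analytic mappings $\varphi_j$. No curvature or nonresonance hypothesis is imposed. Such a functional can be large only if each factor correlates with a function on a nilmanifold, evaluated along a mapping whose coordinates come from abelian relations among the $\varphi_j$. A converse holds, and weak limits of products are described in the same terms. It follows that multilinear oscillatory integrals with nondegenerate analytic phase tend to zero, uniformly over bounded functions. This is the qualitative form, for transverse mappings, of a conjecture of Christ.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A product of rapidly oscillating functions can have a large integral. This paper identifies all the ways in which that can happen for the forms
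\begin{equation}\label{form}
\Lambda_\eta(\bff)=\int_U \eta\prod_{j\in J}(f_j\circ\varphi_j),
\end{equation}
and draws consequences for the explicitly oscillatory forms
\begin{equation}\label{oscform}
S_\lambda(\bff)=\int_U e(\lambda\psi)\,\eta\prod_{j\in J}(f_j\circ\varphi_j).
\end{equation}
Here $U\subset\R^D$ is open and connected, $J=\{1,\dots,n\}$, $\varphi_j:U\to\R^{d_j}$ and $\psi:U\to\R$ are real analytic, $\eta\in L^1(U)$, $f_j\in L^\infty(\R^{d_j})$, and $e(s)=e^{2\pi is}$. We write $\weak$ for weak$^*$ convergence in $L^\infty$.

The tuple $(\varphi_j)$ is \emph{transverse} at $x$ if each $\varphi_j$, and each pair $(\varphi_i,\varphi_j)$ with $i\ne j$, is a submersion at $x$. We call it a \emph{web} if it is transverse at some point, hence at almost every point. For nonconstant scalar mappings this costs no generality. Two of them whose differentials are everywhere dependent are functions of one another near almost every point, and their factors can be merged.

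\subsection{Background}
An identity $\sum_j h_j\circ\varphi_j\equiv0$ is called an abelian relation. Most of what is known about nonlinear mappings concerns webs that have only constant abelian relations. For three foliations of the plane with nonzero curvature, Joly, M\'etivier, and Rauch \cite{JMR} proved that the product in \eqref{form} is weakly continuous. Christ \cite{triosc} obtained a bound by Sobolev norms of negative order, extending a special case due to Bourgain \cite{bourgain}. He treated four factors under auxiliary hypotheses in \cite{quad}. Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} proved smoothing inequalities with any number of factors for translations by polynomials of distinct degrees.

When abelian relations are present, two cases are understood. M\'etivier and Schochet \cite{MS} analyzed three resonant waves in the plane. For linear mappings, the form \eqref{form} is controlled by a Gowers norm, and the inverse theorem of Green, Tao, and Ziegler \cite{GTZ} shows that the obstructions are nilsequences.

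The forms \eqref{oscform}, with $\varphi_j$ linear and $\psi$ a polynomial, were studied by Christ, Li, Tao, and Thiele \cite{CLTT}. They proved power decay under restrictions on the dimensions and on the number of factors. In that setting Christ \cite{sublevel} asked when there is uniform decay at any rate at all, and suggested that inverse theorems for Gowers norms should be relevant. In \cite[\S4]{triosc} he conjectured power decay for arbitrary analytic $\varphi_j$, provided that $\psi$ is nowhere a sum $\sum_j h_j\circ\varphi_j$.

\subsection{Three questions}

\begin{question}\label{q1}
For an arbitrary web, which functions $f_1$ make $\Lambda_\eta(\bff)$ large for some choice of bounded $f_2,\dots,f_n$?
\end{question}

\begin{question}\label{q2}
What information about bounded sequences $f_j^\nu$ determines the weak limit of $\prod_j(f_j^\nu\circ\varphi_j)$?
\end{question}

\begin{question}\label{q3}
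For which phases does $S_\lambda(\bff)$ tend to zero as $|\lambda|\to\infty$, uniformly over $\norm{f_j}_\infty\le1$?
\end{question}

Two obstacles arise. For nonlinear mappings, repeated use of the Cauchy--Schwarz inequality generally creates more foliations than it eliminates. One can linearize the mappings at a small scale, but only after bounding the frequencies of the $f_j$. In the presence of abelian relations, arbitrarily high frequencies contribute and cannot be discarded. Information must therefore be carried through an unbounded number of scales with no loss.

\subsection{Content of paper}
We answer the three questions for all webs. The results are formulated in \S\ref{sec:results}, after examples and definitions in \S\S\ref{sec:examples}--\ref{sec:nil}. They are qualitative. In particular, we obtain the decay predicted by Christ's conjecture for transverse mappings, but not the power law that it asserts.

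The proof considers, for each scale $r$, functions that are given on every cube of sidelength $r$ by an analytic orbit in a nilmanifold. In \S\S\ref{sec:tame}--\ref{sec:local} we prove an inverse theorem for such functions, with bounds that do not depend on their complexity. In \S\ref{sec:scales} we project arbitrary functions onto these classes and let $r$ vary. Uniformity of the bounds prevents the form from jumping. Transversality bounds any change in the form by the power $3/2$ of the change in $L^2$ energy. The form is therefore independent of $r$. The proofs are completed in \S\ref{sec:completion}.

The deep external ingredient is the theorem of \cite{GTZ}. Tao \cite{tao} combined that theorem with an energy argument across scales for a different purpose, to obtain cancellation in multilinear Hilbert transforms.

\section{Examples}\label{sec:examples}

Let $\Omega\subset U$ be an open cube on which the web is transverse. Denote by $\cA_j(\Omega)$ the space of all $j$-th components $h_j:\varphi_j(\Omega)\to\R$ of real analytic abelian relations on $\Omega$. It is finite-dimensional; see Lemma~\ref{lem:abel}.

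\begin{example}\label{ex:abelian}
If $(h_j)$ is an abelian relation, then the functions $f_j=e(\lambda h_j)$ have product $1$ on $\Omega$, while $f_j\weak0$ as $\lambda\to\infty$ if $h_j$ is nonconstant. Such relations can be numerous. For the web defined by the intersections of a variable line with a plane curve of degree $n$, Abel's theorem supplies $(n-1)(n-2)/2$ of them \cite{PP}.
\end{example}

\begin{example}\label{ex:enlarge}
The form $S_\lambda$ is the form $\Lambda_\eta$ of the enlarged tuple $(\psi,\varphi_1,\dots,\varphi_n)$, with the extra factor $f_0(t)=e(\lambda t)$. The enlarged tuple inherits every abelian relation of $(\varphi_j)$. Thus Question~\ref{q3} leads to resonant webs even for generic $\psi$.
\end{example}

\begin{example}\label{ex:bol}
Bol's web, which underlies the five-term identity for the dilogarithm \cite{PP}, consists of the functions
\[ x,\quad 1-xy,\quad y,\quad \frac{1-y}{1-xy},\quad\frac{1-x}{1-xy} \]
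on $(0,1)^2$. They satisfy $1-\varphi_j=\varphi_{j-1}\varphi_{j+1}$ for $j\in\Z/5\Z$. Set
\[ a(t)=\lambda\log t,\qquad b(t)=\lambda\log(1-t),\qquad f=e\big(\tfrac12ab-a\lfloor b\rfloor\big), \]
and $a_j=a\circ\varphi_j$. Since $b\circ\varphi_j=a_{j-1}+a_{j+1}$, direct substitution shows that $\prod_j(f\circ\varphi_j)$ depends only on $(a_j)$ modulo $\Z^5$. As $\lambda\to\infty$, that point becomes equidistributed. By choosing a nonzero Fourier coefficient, we find integers $k_j$ for which the functions $f_j=f\,e(k_ja)$ have a product with nonzero weak limit.

Nevertheless $f_j\,e(h^\lambda)\weak0$ for every choice of $h^\lambda\in\cA_j(\Omega)$; see \S\ref{sec:remarks}. So Example~\ref{ex:abelian} does not exhaust the obstructions. The construction is a nonlinear relative of the familiar bracket quadratic examples for four-term progressions.
\end{example}

\section{Nilpotent webs and resonances}\label{sec:nil}

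Apart from lattices, all groups are connected, simply connected nilpotent Lie groups, and all subgroups are closed and connected. We use exponential coordinates to speak of linear and polynomial mappings between groups. Multiplication is then a polynomial of degree at most the step.

A nilmanifold $X=G/\Gamma$ carries an invariant probability measure $dy$. A subgroup $H$ is \emph{rational} if $H\cap\Gamma$ is a lattice in $H$. A \emph{horizontal character} is a continuous homomorphism $\theta:G\to\R$ with $\theta(\Gamma)\subset\Z$. We use freely the standard facts about rational subgroups in \cite[Chapter 5]{CG}. In particular, every proper rational subgroup is annihilated by a nontrivial horizontal character. There are only countably many triples $(G,\Gamma,H)$ with $H$ rational, up to isomorphism.

\begin{definition}
A \emph{nilpotent web} consists of nilmanifolds $X_j=G_j/\Gamma_j$ for $j\in J$, and a rational subgroup $H\subset\prod_jG_j$ that projects onto each $G_j$ and onto each $G_i\times G_j$ with $i\ne j$. It is \emph{reduced} if $H\cap G_j$ is trivial for every $j$. We write $\Gamma=\prod_j\Gamma_j$ and $Y=H\Gamma/\Gamma\subset\prod_jX_j$.
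\end{definition}

\begin{definition}
A \emph{resonance} on $\Omega$, with values in a reduced nilpotent web, is a tuple of real analytic mappings $g_j:\varphi_j(\Omega)\to G_j$ such that
\[ g(x)=\big(g_j(\varphi_j(x))\big)_{j\in J}\in H\quad\text{for all }x\in\Omega. \]
\end{definition}

Abelian relations are the case $G_j=\R$, $H=\{\sum_js_j=0\}$. In Example~\ref{ex:bol}, each $G_j$ is the Heisenberg group with coordinates $(a_j,b_j,c_j)$, and $g_j=(a,b,0)$. The subgroup $H$ is defined by $b_j=a_{j-1}+a_{j+1}$ and $\sum_jc_j=0$.

\begin{lemma}\label{lem:reduced}
In a reduced nilpotent web with $n\ge2$, each $G_j$ has step at most $n-2$. Dividing each $G_j$ by its center yields another reduced nilpotent web. Every linear functional on $\fg_j$ extends to a functional on $\bigoplus_i\fg_i$ that annihilates $\fh$. Consequently, for any resonance the coordinates of $\log g_j$ belong to $\cA_j(\Omega)$.
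\end{lemma}

\begin{proof}
Given $a_2,\dots,a_n\in G_1$, choose for each $i$ an element of $H$ with first component $a_i$ and trivial $i$-th component. The iterated commutator of these elements lies in $H\cap G_1$, which proves the first assertion. If all components of $h\in H$ but the first are central, then $[h,H]\subset H\cap G_1$, so the first is central too. This proves the second. The third holds because $\fh\cap\fg_j=0$.
\end{proof}

\begin{lemma}\label{lem:section}
Let $H$ be a subgroup of a group $G$ of step at most $s$. There is a linear complement $\fm$ of $\fh$ such that each $g\in G$ lies in $\exp(m)H$ for a unique $m=m_H(g)\in\fm$. The mapping $m_H$ is a polynomial of degree at most $\kappa(s)$, a number depending only on $s$. For central $z\in\fg$,
\begin{equation}\label{central}
m_H(ge^z)\equiv m_H(g)+z\pmod{\fh}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\fm$ so that each term of the upper central series is the sum of its intersections with $\fm$ and with $\fh$. Apply induction on $s$ to the quotient by the center, and lift both factors linearly. What remains is a central element depending polynomially on $g$. It splits uniquely into components in $\fm$ and $\fh$.
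\end{proof}

\begin{lemma}\label{lem:products}
Let $H\subset G_1\times\dots\times G_m$ be rational, with $H\cap G_1$ trivial, and let $F\in C(G_1/\Gamma_1)$. On $H$, the function $F(h_1\Gamma_1)$ is a uniform limit of finite sums of products $\prod_{j\ge2}F_j(h_j)$ of bounded continuous functions.
\end{lemma}

\begin{proof}
$H$ is the graph of a rational homomorphism $\rho:H'\to G_1$, where $H'\subset\prod_{j\ge2}G_j$ is rational. Choose additive lattices of rational vectors in the $\fg_j$, and multiply them by a sufficiently divisible integer. Their exponentials are then lattices $\Gamma'_j$ with $\rho(H'\cap\prod_j\Gamma_j')\subset\Gamma_1$. So $F\circ\rho$ descends to a compact subset of $\prod_{j\ge2}G_j/\Gamma'_j$. Apply the Stone--Weierstrass theorem.
\end{proof}

\section{Formulations of results}\label{sec:results}

Let $(\varphi_j:j\in J)$ be a web with $n\ge2$. A \emph{test datum} consists of an open cube $\Omega$ on which the web is transverse, a closed ball $B\subset\varphi_1(\Omega)$, a reduced nilpotent web, and a function $F\in C(X_1)$ with $|F|\le1$.

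\begin{theorem}\label{thm:inverse}
For each $\eta\in L^1(U)$ and $\delta>0$ there exist $c>0$ and a finite list of test data with the following property. Suppose that $\norm{f_j}_\infty\le1$ for all $j$ and that $|\Lambda_\eta(\bff)|\ge\delta$. Then for some datum in the list, and some resonance $(g_j)$ on its cube $\Omega$ with values in its nilpotent web,
\begin{equation}\label{correlation}
\Big|\int_B f_1(t)\,F(g_1(t)\Gamma_1)\,dt\Big|\ge c.
\end{equation}

Conversely, for each test datum and each $c>0$ there exist $\eta\in L^1(U)$ and $\delta>0$ with the following property. If $\norm{f_1}_\infty\le1$ and \eqref{correlation} holds for some resonance, then $|\Lambda_\eta(\bff)|\ge\delta$ for some $f_2,\dots,f_n$ bounded by $1$.
\end{theorem}

By Lemma~\ref{lem:reduced}, the group in \eqref{correlation} has step at most $n-2$, and
\[ g_1(t)=\exp\Big(\sum_i h^i(t)\,\xi_i\Big), \]
where $(h^i)$ is a basis of $\cA_1(\Omega)$. The vectors $\xi_i\in\fg_1$ play the role of frequencies and may be arbitrarily large.

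The next result answers Question~\ref{q2}. Up to an arbitrarily small error, a weak limit of products is computed by averaging profiles over $Y$.

\begin{theorem}\label{thm:structure}
Every point at which the web is transverse lies in an open cube $\Omega$ with the following property. Let $\norm{f_j^\nu}_\infty\le1$ and $\eps>0$. After passage to a subsequence, there exist a reduced nilpotent web, resonances $(g_j^\nu)$ on $\Omega$ with values in it, and functions $F_j\in L^\infty(\varphi_j(\Omega)\times X_j)$ such that:
\begin{enumerate}
\item[(a)] $\Phi(g^\nu\Gamma)\weak\int_Y\Phi\,dy$ on $\Omega$, for every $\Phi\in C(Y)$;
\item[(b)] $f_j^\nu\,\Phi(g_j^\nu\Gamma_j)\weak\int_{X_j}F_j(\cdot,y)\Phi(y)\,dy$ on $\varphi_j(\Omega)$, for every $\Phi\in C(X_j)$;
\item[(c)] $\prod_j(f_j^\nu\circ\varphi_j)$ has a weak limit, whose distance in $L^1(\Omega)$ from
\[ x\mapsto\int_Y\prod_{j\in J}F_j(\varphi_j(x),y_j)\,dy \]
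is at most $\eps$.
\end{enumerate}
\end{theorem}

Call $\psi$ \emph{nondegenerate} if there is no nonempty open set on which $\psi=\sum_jh_j\circ\varphi_j$ with $h_j$ real analytic.

\begin{theorem}\label{thm:decay}
Let $(\varphi_j)$ be any web, or any finite family of nonconstant real analytic scalar functions. Then $\psi$ is nondegenerate if and only if, for every $\eta\in L^1(U)$,
\[ \sup_{\norm{f_j}_\infty\le1}|S_\lambda(\bff)|\longrightarrow0\quad\text{as }|\lambda|\to\infty. \]
\end{theorem}

\begin{corollary}\label{cor:sublevel}
If $\psi$ is nondegenerate and $K\subset U$ is compact, then
\[ \Big|\Big\{x\in K:\big|\psi(x)-\sum_jh_j(\varphi_j(x))\big|<\eps\Big\}\Big|\longrightarrow0\quad\text{as }\eps\to0, \]
uniformly over all measurable real-valued functions $h_j$.
\end{corollary}

For polynomial phases and rationally commensurate linear mappings, not necessarily transverse, this was proved in \cite{sublevel}.

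\begin{corollary}\label{cor:single}
The following are equivalent.
\begin{enumerate}
\item[(i)] Each space $\cA_1(\Omega)$ consists of constants.
\item[(ii)] If $f_j^\nu$ are uniformly bounded and $f_1^\nu\weak0$, then $\prod_j(f_j^\nu\circ\varphi_j)\weak0$.
\end{enumerate}
\end{corollary}

The mappings $\varphi_2,\dots,\varphi_n$ may satisfy any number of relations among themselves.

\section{Tame mappings and equidistribution}\label{sec:tame}

Fix a nonprincipal ultrafilter on $\mathbb N$. An \emph{internal} number, set, or function is a sequence of such objects, taken modulo the ultrafilter. Operations and relations are interpreted termwise. Constant sequences are \emph{standard}. An internal quantity is \emph{bounded} if its values lie in a standard compact set. It then has a standard part $a^\circ$, its limit along the ultrafilter. We write $a\approx b$ if $a-b$ is infinitesimal. Nilmanifolds, the functions $F,\Phi,\eta$, and the constants $C,c,M,N,\delta,\eps$ are always standard.

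If $A(x,a)$ is real analytic near a compact set $K$, then there exists $N$ such that near $K$,
\begin{equation}\label{noether}
|\partial_x^\alpha A|\le C_\alpha\sum_{|\beta|\le N}|\partial_x^\beta A|\quad\text{for every }\alpha.
\end{equation}
Indeed, rings of analytic germs are Noetherian. So near each point, all $x$-derivatives of some order are analytic combinations of those of lower order. Differentiate these identities and use compactness. This fact is also exploited in \cite{triosc}.

\begin{definition}
An internal function on a standard closed cube $P$ is \emph{tame} if it has the form $\lambda A(\cdot,a)$. Here $\lambda$ is any internal real number, $a$ is a bounded internal vector, and $A$ is standard and real analytic near $P\times\{a^\circ\}$. A mapping $g:P\to G$ is tame if $\log g$ is. It is \emph{irrational} if, in addition, $\nabla(\theta\circ g)$ is unbounded for every nontrivial horizontal character $\theta$.
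\end{definition}

Products and derivatives of tame functions are tame. So are sums, since the ratio of the smaller to the larger of two factors $\lambda$ can be made a new parameter.

\begin{lemma}\label{lem:bernstein}
Any nonzero tame function $u$, scalar or vector-valued, equals $\lambda u_1$, where $u_1$ is infinitely close in every $C^k(P)$ to a standard smooth function that is nonzero almost everywhere. In particular, if $u$ is bounded on a nonempty standard open set, then $u$ and each of its derivatives are bounded on $P$.
\end{lemma}

\begin{proof}
By \eqref{noether}, $m=\sum_{|\beta|\le N}|\partial^\beta u|^2$ satisfies $|\nabla m|\le Cm$. So $m$ is comparable on $P$ to a constant $\lambda^2$. All derivatives of $u/\lambda$ are then bounded. Its standard part is smooth and vanishes nowhere to infinite order, so has a null zero set.
\end{proof}

Thus irrationality is unaffected by multiplication by bounded tame mappings.

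The next two lemmas adapt the equidistribution and factorization theorems for polynomial orbits in \cite{GT}. Dilated curves were treated in \cite{KSS}. The first proof is a version of Parry's argument \cite{parry} and uses Mautner's phenomenon.

\begin{lemma}\label{lem:equi}
If $g:P\to G$ is irrational, then for every $F\in C(P\times X)$,
\[ \int_PF(x,g(x)\Gamma)\,dx\approx\int_P\int_XF(x,y)\,dy\,dx. \]
\end{lemma}

\begin{proof}
Let $\mu(F)$ be the standard part of the left-hand side. We use induction on $\dim G$. By Fourier expansion, we may assume that $F$ transforms under the center by a character $\zeta$. If $\zeta$ is trivial, or if the center has dimension at least $2$, then $F$ descends to a nilmanifold of lower dimension. So assume that the center is one-dimensional and that $\zeta$ is nontrivial. We must show that $\mu(F)=0$.

The function $|F|$ descends to the quotient by the center, so $|\mu(F)|\le\norm{F}_{L^1}$ by induction. Hence there is a bounded function $v$, transforming by $\zeta$, such that $\mu(F)=\iint F\bar v$ for all such $F$.

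Some logarithmic derivative $(\partial_ig)g^{-1}$ is unbounded. By Lemma~\ref{lem:bernstein} it equals $\lambda(\xi(x)+o(1))$, with $\lambda$ unbounded and with $\xi$ standard, smooth, and nonzero almost everywhere. Therefore $g(x+se_i/\lambda)g(x)^{-1}\approx e^{s\xi(x)}$ for standard $s$. It follows that $\mu$, and hence $v$, is invariant under $(x,y)\mapsto(x,e^{s\xi(x)}y)$. So for almost every $x$, the stabilizer of $v(x,\cdot)\in L^2(X)$ has a nonzero Lie algebra $\mathfrak s$.

Choose $0\ne\xi\in\mathfrak s$ as deep as possible in the lower central series. If $\xi$ is not central, there exist $\xi'$ and $k\ge1$ with $\operatorname{ad}_\xi^k\xi'\ne0=\operatorname{ad}_\xi^{k+1}\xi'$. For any real $u$,
\[ e^{s\xi}\exp(us^{-k}\xi')e^{-s\xi}\longrightarrow\exp(u\operatorname{ad}_\xi^k\xi'/k!)\quad\text{as }s\to\infty. \]
The left-hand side moves $v(x,\cdot)$ by the same distance as $\exp(us^{-k}\xi')$ does, and that distance tends to $0$. So $\operatorname{ad}_\xi^k\xi'\in\mathfrak s$, contrary to the choice of $\xi$. Thus the center fixes $v(x,\cdot)$, and $v=0$.
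\end{proof}

\begin{lemma}\label{lem:factor}
Let $g:P\to G$ be tame, and bounded at some point. There is a rational subgroup $H$ such that $b=\exp m_H(g)$ is bounded and $b^{-1}g$ is an irrational mapping into $H$.
\end{lemma}

\begin{proof}
The function $m_H(g)$ is bounded if and only if $g$ takes values in $KH$ for some standard compact set $K$. Choose a rational $H$ of minimal dimension with this property. Suppose that $\theta(b^{-1}g)$ has bounded gradient for a nontrivial horizontal character $\theta$ of $H$. It is then bounded, since it is bounded at one point. So $\ker\theta$ has the same property, which is a contradiction.
\end{proof}

Boundedness at any prescribed point can be arranged without changing $g\Gamma$, by multiplying $g$ on the right by an internal element of $\Gamma$.

\section{Approximate resonances}\label{sec:approx}

Fix a point $\bar x$ at which the web is transverse. The next lemma is a quantitative form of Abel's classical method of elimination; see \cite{PP}.

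\begin{lemma}\label{lem:abel}
Let $\Psi(x,x_0)$ be vector-valued and analytic near $(\bar x,\bar x)$. There exist $C$ and vector-valued functions $A_j(t,x_0)$, analytic near $(\varphi_j(\bar x),\bar x)$, with the following property for all $x_0$ near $\bar x$ and all small $r$. Suppose that $h_j$ are smooth, $v$ is a constant vector, and
\[ \sum_jh_j\circ\varphi_j=v\cdot\Psi(\cdot,x_0)+S\quad\text{in }B(x_0,r). \]
Then there are constant vectors $v_j$ such that for $|t-\varphi_j(x_0)|\le r/C$,
\[ |h_j(t)-v_j\cdot A_j(t,x_0)|\le C\sum_{k<n}r^k\norm{\nabla^kS}_\infty. \]
\end{lemma}

\begin{proof}
Let $Z$ be the vector with entries $Z_{j,\alpha}=(\partial^\alpha h_j)\circ\varphi_j$, for $j\in J$ and $|\alpha|\le n-2$. Fix $j$. For each $i\ne j$ there is an analytic vector field $V_i$ such that $V_i\varphi_i=0$ and $V_i\varphi_j$ is any prescribed coordinate vector. Apply $\prod_{i\ne j}V_i$ to $\Sigma=\sum_ih_i\circ\varphi_i$. The $j$-th term yields any prescribed derivative of $h_j$ of order $n-1$. In every other term the derivatives of that order drop out.

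Thus $\nabla Z$ is a linear combination, with analytic coefficients, of $Z$ and of derivatives of $\Sigma$ of order less than $n$. The latter occur only in the equations with $|\alpha|=n-2$. Solve this system along the segment from $x_0$ to $x$. The result is
\[ Z(x)=\Theta(x,x_0)Z(x_0)+\Theta'(x,x_0)v+Z'(x), \]
where $\Theta,\Theta'$ are fixed analytic matrices, and $Z'$ is the solution with source $S$ and zero initial data. Gronwall's inequality, applied to $\sum_{j,\alpha} r^{|\alpha|}|Z'_{j,\alpha}|$, bounds that sum by $C\sum_{k<n}r^k\norm{\nabla^kS}_\infty$. Finally, restrict $Z_{j,0}$ to a section of $\varphi_j$ through $x_0$ that depends analytically on $x_0$.
\end{proof}

We now fix a finite supply of phases. Let $A_j^0(t,x_0)=(1,t)$. Given $A_j^{s-1}$, let $\Psi^s$ list all monomials of degree at most $\kappa(n)$ in the components of the functions $A_j^{s-1}(\varphi_j(x),x_0)$, $j\in J$. Let $A_j^s$ consist of $A_j^{s-1}$ together with the functions that Lemma~\ref{lem:abel} associates to $\Psi^s$. From now on $A_j$ denotes $A_j^n$.

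Choose small closed cubes $B_j$ centered at $\varphi_j(\bar x)$, and then a small closed cube $Q$ centered at $\bar x$. We require that $A_j$ be analytic near $B_j\times Q$, that $\varphi_j(Q)$ lie in the interior of $B_j$, and that these applications of Lemma~\ref{lem:abel} be valid for all $x_0\in Q$. We also require that each pair $(\varphi_i,\varphi_j)$ with $i\ne j$ be part of an analytic coordinate system near $Q$.

We consider mappings $\phi_j:P\to P_j$ in two situations. In the \emph{macroscopic} one, $P=Q$, $P_j=B_j$, and $\phi_j=\varphi_j$. In the \emph{microscopic} one, $r>0$ is infinitesimal, $x_0\in Q$ is internal, and
\[ \phi_j(x)=r^{-1}\big(\varphi_j(x_0+rx)-\varphi_j(x_0)\big),\qquad P=[-1,1]^D,\qquad P_j=[-R,R]^{d_j}, \]
with $R$ a fixed large constant. Then $\phi_j^\circ=d\varphi_j(x_0^\circ)$ is linear. In both situations, composition with $\phi_j$ preserves tameness.

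A \emph{wave} on $P_j$ is a function $F(t,g(t)\Gamma)$, with $g$ tame, $F$ continuous, and $|F|\le1$. Suppose that $g$ is irrational and that $f$ is any bounded internal measurable function. By Lemma~\ref{lem:equi}, there is a unique $F\in L^\infty(P_j\times X)$ with
\[ \int f(t)\,\Phi(t,g(t)\Gamma)\,dt\approx\iint F\Phi\quad\text{for all continuous }\Phi. \]
We call $F$ the \emph{profile} of $f$ along $g$. Passage to the profile increases neither the $L^2$ norm nor the $L^\infty$ norm.

\begin{lemma}\label{lem:joint}
Given waves $f_j$, there exist a reduced nilpotent web and irrational mappings $g_j:P_j\to G_j$ with the following properties. The mapping $g=(g_j\circ\phi_j)$ factors as $bg'$, with $b$ bounded and tame and $g'$ irrational in $H$. The profiles $F_j$ of $f_j$ along $g_j$ are continuous, and for all $\eta\in C(P)$,
\begin{equation}\label{joint}
\int_P\eta\prod_j(f_j\circ\phi_j)\approx\int_P\eta(x)\int_Y\prod_jF_j\big(\phi_j^\circ(x),b_j^\circ(x)y_j\big)\,dy\,dx.
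\end{equation}
\end{lemma}

\begin{proof}
Write $f_j=F_j(t,g_j(t)\Gamma_j)$, with $g_j$ bounded at $\phi_j(x_*)$ for some fixed $x_*\in P$. Apply Lemma~\ref{lem:factor} to each $g_j$, and absorb the standard part of the bounded factor into $F_j$. We may thus assume that $g_j$ is irrational. Now apply Lemma~\ref{lem:factor} to $g$. This defines $H$, and Lemma~\ref{lem:equi} gives \eqref{joint}.

Suppose that $H$ does not project onto $G_i\times G_j$. Then $\theta_i(g_i)\circ\phi_i+\theta_j(g_j)\circ\phi_j$ is bounded for some horizontal characters $\theta_i,\theta_j$, not both trivial. By transversality and Lemma~\ref{lem:bernstein}, both $\theta_i(g_i)$ and $\theta_j(g_j)$ have bounded gradients. This contradicts irrationality.

The group $N_j=H\cap G_j$ is rational and normal in $G_j$. Since $\prod_jN_j\subset H$, the right-hand side of \eqref{joint} is unchanged when each $F_j$ is averaged over $N_j$-orbits. This average is the profile of $f_j$ along the image of $g_j$ in $G_j/N_j$. Passing to these quotients makes the nilpotent web reduced.
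\end{proof}

These conclusions persist, with the obvious changes in $F_j,b,g'$, if each $g_j$ is multiplied on the left by a bounded tame mapping. We call this an \emph{adjustment}. We may also multiply $b$ on the right by a bounded tame mapping into $H$, and so may take $b=\exp m_H(g)$.

\begin{lemma}\label{lem:micro}
In the microscopic situation, after an adjustment, $\log g_j(t)$ is a linear function of $A_j(\varphi_j(x_0)+rt,x_0)$. Moreover $b^\circ$ is then a polynomial of degree at most $N$, where $N$ depends only on the web and on $Q$.
\end{lemma}

\begin{proof}
We prove the first assertion with $A_j^s$ in place of $A_j$, by induction on the largest step $s$ of the groups. We use only that the nilpotent web is reduced and that $m_H(g)$ is bounded. By Lemma~\ref{lem:reduced}, $s\le n-2$. The case $s=0$ is trivial.

Apply the induction hypothesis to the quotients by the centers, and lift the adjustment linearly. This gives $g_j=e^{u_j}e^{z_j}$, where $u_j$ is linear in $A_j^{s-1}$ and $z_j$ is central and tame. Put $u=(u_j\circ\phi_j)$. If $\ell=(\ell_j)$ annihilates $\fh$, then \eqref{central} gives
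\[ \sum_j\ell_j(z_j)\circ\phi_j=-\ell(m_H(e^u))+\ell(m_H(g)). \]
The first term on the right is linear in $\Psi^s(x_0+rx,x_0)$. The second is bounded, as are its derivatives. By Lemma~\ref{lem:abel}, $\ell_j(z_j)$ differs by a bounded amount from a linear function of $A_j^s$ on a standard ball. By Lemma~\ref{lem:bernstein} the same holds on $P_j$. Every functional $\ell_j$ occurs, by Lemma~\ref{lem:reduced}. A central adjustment removes the bounded errors and completes the induction.

Each coordinate $w$ of $m_H(g)$ now has the form $v\cdot\Psi^{n+1}(x_0+rx,x_0)$. Apply \eqref{noether} to $v\cdot\Psi^{n+1}$, with $x_0$ and the unit vector $v/|v|$ as parameters. For $|\alpha|=N+1$ this gives
\[ |\partial^\alpha w|\le Cr\sum_{|\beta|\le N}|\partial^\beta w|\approx0. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:macro}
In the macroscopic situation, after an adjustment, $g$ takes values in $H$. Thus we may take $b\equiv1$.
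\end{lemma}

\begin{proof}
Use induction on the step as before. We may then assume that $u=\log g$ takes values in $\fh+\fz$, where $\fz$ is the center of $\fg=\bigoplus_j\fg_j$. By \eqref{central}, $u$ is bounded modulo $\fh$. Apply Lemma~\ref{lem:abel} with $x_0=\bar x$, $v=0$, and $r$ standard. It shows that $(\log g_j)$ differs by bounded functions from an internal element of the standard finite-dimensional space
\[ V=\bigoplus_j\operatorname{span}A_j(\cdot,\bar x)\otimes\fg_j. \]
Composition with the $\varphi_j$ defines a standard linear mapping $V\to C(Q,\fg/\fh)$. An element of $V$ with bounded image differs by a bounded vector from an element of the kernel.

Hence there are bounded tame $w_j$ such that $u-w\in\fh$, where $w=(w_j\circ\varphi_j)$. Then $w\in\fh+\fz$, so all brackets formed from $u$ and $w$ lie in $\fh$. By the Baker--Campbell--Hausdorff formula, $e^{-w}e^u\in H$.
\end{proof}

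\section{Linear mappings and Gowers norms}\label{sec:gowers}

For a function $f$ on $\R^m$, with $\mathcal C$ denoting complex conjugation, let
\[ \norm{f}_{U^k}^{2^k}=\int_{(\R^m)^{k+1}}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(z+\omega\cdot v)\,dz\,dv. \]
On $\Z^m$ use the same definition with counting measure.

Enumerate a countable set of pairs $(X,F)$, with $F\in C(X)$ and $|F|\le1$. We require that every nilmanifold occur with a dense set of such $F$, and that the set be closed under conjugation and tensor products. A \emph{nilfunction of complexity at most $M$} on a vector space is a function $F(p(t)z)$. Here $(G/\Gamma,F)$ is among the first $M$ pairs, $z\in G/\Gamma$, and $p$ is a polynomial mapping into $G$ of degree at most $M$. Neither the coefficients of $p$ nor the number of variables is restricted.

\begin{theorem}[Green--Tao--Ziegler \cite{GTZ}]\label{thm:GTZ}
For $k\ge2$ and $\delta>0$ there exists $M$ with the following property. Let $f:\Z\to\mathbb C$ be bounded by $1$ and supported in $[1,T]$, with $\norm{f}_{U^k}^{2^k}\ge\delta T^{k+1}$. Then $|\sum_if(i)F(a^iz)|\ge T/M$ for one of the first $M$ pairs $(G/\Gamma,F)$, some $a\in G$, and some $z\in G/\Gamma$.
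\end{theorem}

We have replaced the bounded set of Lipschitz functions in \cite{GTZ} by a finite net. The next two lemmas are continuous versions of standard facts.

\begin{lemma}\label{lem:inverse}
Let $k\ge2$. Let $f$ be bounded by $1$ and supported in a given cube in $\R^m$, with $\norm{f}_{U^k}\ge\delta$. Then $|\int fw|\ge1/M$ for a nilfunction $w$ of complexity at most $M$. Here $M$ depends only on $k$, $\delta$, and the cube.
\end{lemma}

\begin{proof}
By approximation in $L^1$, assume that $f(t)=f'(\lfloor Tt\rfloor)$, with $T$ large and $f'$ defined on $\Z^m$. The Gowers--Cauchy--Schwarz inequality gives $\norm{f'}_{U^k}^{2^k}\ge\delta^{2^k}T^{m(k+1)}$. The homomorphism $\ell(i)=\sum_li_l(CT)^{l-1}$ maps the support of $f'$ into an interval of length $O(T^m)$. For large $C$ it is injective there, and creates no new solutions of $i+i'=i''+i'''$, so it preserves the norm. By Theorem~\ref{thm:GTZ}, $f'$ correlates with $F(p_0(i)\Gamma)$, where $p_0(i)=a^{\ell(i)}a'$.

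Let $G^\sharp$ be the group of polynomial mappings $p:\R^m\to G$ whose coefficients of each degree $l\ge1$ lie in the $l$-th term of the lower central series. Those with $p(\Z^m)\subset\Gamma$ form a lattice $\Gamma^\sharp$. Form the nilmanifold $(\R^m\ltimes G^\sharp)/(\Z^m\ltimes\Gamma^\sharp)$, with the convention $v^{-1}pv=p(\cdot-v)$. For $\zeta\in C_c((0,1)^m)$ with $0\le\zeta\le1$, the formula
\[ F^\sharp(vp)=\sum_{i\in\Z^m}\zeta(v-i)F(p(i)\Gamma) \]
defines a continuous function on it. If $\int\zeta$ is close to $1$, then $f$ correlates with $F^\sharp((Tt)p_0)$. Only finitely many $F^\sharp$ arise, and each can be approximated by a function in our list.
\end{proof}

\begin{lemma}\label{lem:neumann}
Let $\ell_0,\dots,\ell_k$ be linear mappings on $\R^m$, with $k\ge1$ and $\norm{\ell_0}\le C$. Suppose that for each $i\ge1$, $\ell_0$ has a right inverse of norm at most $C$ with values in $\ker\ell_i$. Let $K$ be a convex subset of $B(0,C)$, and let $w$ be a nilfunction of complexity at most $C$. Let $|f_i|\le1$, with $f_0$ compactly supported. If
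\[ \Big|\int_Kw\prod_{i=0}^k(f_i\circ\ell_i)\Big|\ge1/C, \]
then $\norm{f_0}_{U^{k'}}\ge c$, where $k'\ge2$ and $c>0$ depend only on $C,k,m$.
\end{lemma}

\begin{proof}
First let $w=1$, and denote the right inverses by $\sigma_i$. Translate the variable $z$ by $\sum_i\sigma_iv_i$, and average over $v_i$ in a small ball. This changes the integral only slightly. The $i$-th factor is independent of $v_i$. Apply the Cauchy--Schwarz inequality once in each $v_i$, and integrate the resulting nonnegative function of $\ell_0z$ over the whole space. We obtain
\[ c\le\int\mu(h)\int\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f_0(t+\omega\cdot h)\,dt\,dh\le\norm{\mu}_2\norm{f_0}_{U^{k+1}}^{2^k}, \]
where $\mu$ is a fixed bounded probability density.

For $w=F(p(\cdot)y)$ we use the parallelepiped constraint of Host and Kra, as in \cite[\S11]{GTprimes}. Assume that $C$ is an integer. For $l\ge1$ let $\fg_{(l)}$ be the $\lceil l/C\rceil$-th term of the lower central series, and let $\fg_{(0)}=\fg$. Fix $q$ such that $\fg_{(q)}=0$ for each of the finitely many groups that can occur. The mappings
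\[ \{0,1\}^q\ni\omega\mapsto\sum_{S}\Big(\prod_{i\in S}\omega_i\Big)\xi_S,\qquad\xi_S\in\fg_{(|S|)}, \]
form a rational subalgebra of $\fg^{\{0,1\}^q}$. It contains the constants and every tuple $(\log p(z+\omega\cdot v))_\omega$. Its elements have alternating sum zero, so it meets the factor $\omega=0$ trivially.

By Lemma~\ref{lem:products}, $w(z)$ is uniformly close to a sum of boundedly many products $\prod_{\omega\ne0}w_\omega(z+\omega\cdot v)$ of uniformly bounded functions. Substitute this sum and integrate over $v\in[0,1]^{mq}$. The new linear mappings $z+\omega\cdot v$ satisfy the hypothesis, so the case $w=1$ applies.
\end{proof}

\section{A twisted linear model}\label{sec:model}

We now analyze the right-hand side of \eqref{joint} in the microscopic situation. Fix $n\ge1$, $N\ge1$, and a compact set $\mathcal L$ of transverse tuples of linear mappings $L_j$ with $L_j(P)\subset P_j$. Consider
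\[ \cT(F_1,\dots,F_n)=\int_P\int_Y\prod_jF_j\big(L_jx,b_j(x)y_j\big)\,dy\,dx. \]
Here $(L_j)\in\mathcal L$, the nilpotent web has step at most $N$ and need not be reduced, and $b_j:\R^D\to G_j$ are polynomials of degree at most $N$. The functions $F_j$ are continuous and bounded by $1$. All bounds must be independent of the dimensions of the groups and of the coefficients of the $b_j$.

A continuous function $\chi$ on $P_j\times G/\Gamma$ is \emph{$M$-structured} if
\[ \chi(t,e^\xi\Gamma)=\int F'(p(t,\xi)z)\,d\mu(z), \]
where $\mu$ is a probability measure and the integrands are nilfunctions of $(t,\xi)$ of complexity at most $M$.

\begin{proposition}\label{prop:model}
If $|\cT(F_1,\dots,F_n)|\ge\delta$, then $|\iint F_1\chi|\ge1/M$ for some $M$-structured $\chi$. Here $M$ depends only on $\delta,n,N,\mathcal L,R$.
\end{proposition}

For $\xi\in\fg$ and $y\in X$, write $F^{\xi,y}(t,s)=F(t,e^{s\xi}y)$ on $P_1\times[0,1]$, and extend this function by zero.

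\begin{lemma}\label{lem:lines}
Let $X=G/\Gamma$ have step at most $N$, let $F\in C(P_1\times X)$, and let $\mathcal B\subset C(P_1)$ be compact. Suppose that for every $\xi\in\fg$ there exist $y\in X$, $\beta\in\mathcal B$, and a nilfunction $w$ of complexity at most $M$ with
\[ \Big|\iint F^{\xi,y}(t,s)\beta(t)w(t,s)\,dt\,ds\Big|\ge c. \]
Then $|\iint F\beta\chi|\ge c$ for some $\beta\in\mathcal B$ and some $M'$-structured $\chi$, where $M'$ depends only on $M,N$.
\end{lemma}

\begin{proof}
Choose $\xi_0$ annihilated by no nontrivial horizontal character. Use the hypothesis with $\xi=\lambda\xi_0$ and $\lambda$ unbounded, and replace $\beta$ by its standard part. Write $y=a\Gamma$ with $a$ bounded. Write $w=F'(p(t,s)\Gamma')$, where $p$ is an internal polynomial mapping into $G'$, of degree bounded in terms of $M$, which is bounded at some point $(t_*,0)$.

Apply Lemma~\ref{lem:factor} to $(e^{s\xi}a,p(t,s))$. We obtain a rational subgroup $H'\subset G\times G'$ and a bounded factor, which is a polynomial of degree bounded in terms of $M,N$. Since $e^{s\xi}a$ is irrational, $H'$ projects onto $G$. Choose a linear mapping $\sigma:G\to G'$ whose graph lies in $H'$. After right multiplication by a mapping into that graph, the bounded factor has the form $(1,b(t,s))$, still of bounded degree.

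Let $\mu$ be the invariant probability measure on the fiber over $\Gamma\in X$ of the orbit of $H'$. The conditional measure over $h\Gamma$ is then the translate of $\mu$ by $\sigma(h)$. By Lemma~\ref{lem:equi}, the given integral is infinitely close to $\int_0^1\iint F\beta\chi_s\,ds$, where
\[ \chi_s(t,h\Gamma)=\int F'\big(b^\circ(t,s)\sigma(h)z\big)\,d\mu(z). \]
Some $\chi_s$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
All constants below have the permitted dependence. By Lemmas~\ref{lem:inverse} and~\ref{lem:lines}, it suffices to show that for some $k\ge2$ and $c>0$,
\begin{equation}\label{goal}
\int_{X_1}\norm{F_1^{\xi,y}}_{U^k}^{2^k}\,dy\ge c\quad\text{for every }\xi\in\fg_1.
\end{equation}
We use induction on $n$. For $n=1$ only Step 3 is needed.

\medskip\noindent
\emph{Step 1. If $n\ge2$, then each $F_j$ correlates with a product $\beta(t)\chi(t,y)$, where $\beta$ is continuous, $|\beta|\le1$, and $\chi$ is $M$-structured.}

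By symmetry take $j=1$. Let $H_0$ be the kernel of $H\to G_n$. Let $\mu$ be the law of a pair $(y,y')$ of independent points on a random $H_0$-orbit in $Y$. The factor $F_n$ is constant on these orbits, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{doubled}
\int_P\int\prod_{j<n}F_j(L_jx,b_j(x)y_j)\,\overline{F_j(L_jx,b_j(x)y'_j)}\,d\mu(y,y')\,dx\ge c.
\end{equation}
Since $H_0$ projects onto $G_1$, the pair $(y_1,y_1')$ is uniformly distributed in $X_1^2$.

Project $\mu$ to $\prod_{j<n}X_j^2$, and decompose it into ergodic components for the diagonal action of $H$. By the nilpotent case of Ratner's theorem \cite{ratner}, each component is the invariant measure on a compact orbit $Y'$ of a subgroup that contains the image of $H$. Some $H$-orbit is dense in $Y'$. The projection $X'_j$ of $Y'$ to $X_j^2$ is therefore a nilmanifold in which an orbit of the diagonal copy of $G_j$ is dense. Since $H$ projects onto $G_i\times G_j$, $Y'$ projects onto $X'_i\times X'_j$.

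Thus each component is a nilpotent web with $n-1$ factors and step at most $N$. Its contribution to \eqref{doubled} is a form of type $\cT$, with polynomials $(b_j,b_j)$. Apply the induction hypothesis, with the vector $(\xi,\xi)$, to those components whose contributions are large. After integration over the components,
\[ \iint_{X_1^2}\big\|F_1^{\xi,y}\,\overline{F_1^{\xi,y'}}\big\|_{U^k}^{2^k}\,dy\,dy'\ge c. \]

The left-hand side is the integral of $|\int_{X_1}\Phi|^2$ over all parallelepipeds $(t_\omega,s_\omega)$ in $P_1\times[0,1]$, where $\Phi(y)=\prod_\omega\mathcal C^{|\omega|}F_1(t_\omega,e^{s_\omega\xi}y)$. Now
\[ \Big|\int_{X_1}\Phi\Big|^2\le\int_{X_1}\Big|\int_0^1\Phi(e^{u\xi}y)\,du\Big|^2dy. \]
So for some $y$, the function $f(t,s)=F_1(t,e^{s\xi}y)$ satisfies
\[ \int\prod_\omega\mathcal C^{|\omega|}\Big[f(t_\omega,s_\omega+u)\,\overline{f(t_\omega,s_\omega+u')}\Big]\ge c, \]
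the integral being over those parallelepipeds and over $u,u'\in[0,1]$.

Regard the bracket with $\omega=0$ as a single function of $\ell_0=(t_0,s_0+u,s_0+u')$, and treat all other factors separately. Lemma~\ref{lem:neumann} applies, since the argument of any other factor can be set to zero by changing one edge of the parallelepiped. By Lemma~\ref{lem:inverse}, $f(t,s)\overline{f(t,s')}$ correlates on $P_1\times[0,2]^2$ with a nilfunction of bounded complexity. (Leng \cite{leng} proves a much more precise inverse theorem for mixed norms of this kind.)

Fix $s'$ and rescale $s$. This verifies the hypothesis of Lemma~\ref{lem:lines} for the arbitrary vector $2\xi$, with $\mathcal B=\{\overline{F_1(\cdot,y')}:y'\in X_1\}$. Step 1 follows.

\medskip\noindent
\emph{Step 2. We may assume that $F_j=\beta_j\chi_j$ is such a product for every $j\ge2$.}

Write $\cT=\iint F_jD_j$, where $D_j$ is determined by the other factors. Then $|D_j|\le C$ and $\norm{D_j}_2\ge c$. So $\cT$ remains large when $F_j$ is replaced by a continuous approximation to $\overline{D_j}/C$. By Step 1, $\overline{D_j}$ correlates with some $\beta\chi$. Hence $\cT$ remains large when $F_j$ is replaced by $\overline{\beta\chi}$. Do this successively for $j=2,\dots,n$.

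\medskip\noindent
\emph{Step 3. Proof of \eqref{goal}.}

Lift $b_1(x)$ linearly to $a(x)\in H$, and lift $\xi$ to $\tilde\xi\in\fh$. In $\cT$, substitute $a(x)^{-1}e^{s\tilde\xi}y$ for $y$, and integrate over $s\in[0,1]$. The first factor becomes $F_1^{\xi,y_1}(L_1x,s)$. For fixed $y$, the product of the functions $\chi_j$ becomes an average of nilfunctions of $(x,s)$ of bounded complexity. So for all $y$ in a set of measure at least $c$, there is such a nilfunction $w$ with
\[ \Big|\int_P\int_0^1F_1^{\xi,y_1}(L_1x,s)\,w(x,s)\prod_{j\ge2}\beta_j(L_jx)\,ds\,dx\Big|\ge c. \]
Lemma~\ref{lem:neumann} applies by transversality; if $n=1$, include a constant factor with the zero mapping. It gives \eqref{goal}.
\end{proof}

\section{Local bound}\label{sec:local}

Equip each $B_j$ with the Loeb measure \cite{loeb} associated to Lebesgue measure. The elements of $L^\infty$ for this measure are precisely the standard parts of bounded internal measurable functions. We pass freely between the two descriptions.

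Fix a continuous $\eta$ supported in the interior of $Q$, and let $\Lambda$ denote the standard part of $\Lambda_\eta$. Transversality gives $\norm{(f_i\circ\varphi_i)(f_j\circ\varphi_j)}_{L^2(Q)}\le C\norm{f_i}_2\norm{f_j}_2$. Hence for functions bounded by $2$ and distinct indices $i,j,l$,
\begin{equation}\label{trivial}
|\Lambda(\bff)|\le C\norm{\eta}_\infty\norm{f_i}_2,\qquad
|\Lambda(\bff)|\le C\norm{\eta}_\infty\norm{f_i}_2\norm{f_j}_2\norm{f_l}_2.
\end{equation}

A \emph{scale} is a number $r=2^{-k}$ with $k$ an internal positive integer. A \emph{type} consists of the following standard data: a nilmanifold $X=G/\Gamma$, a compact subset $K$ of a Euclidean space, a $\fg$-valued function $A$ analytic near $\{0\}\times K$, and $F\in C(K\times X)$. Let $r$ be infinitesimal. An internal function has this type at scale $r$ if on every dyadic cube $I$ of sidelength $r$, with center $t_I$, it equals
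\[ F\big(a_I,\exp(\lambda_IA(t-t_I,a_I))\Gamma\big) \]
for some $a_I\in K$ and some real $\lambda_I$.

Let $\cP_j(r)$ be the set of functions on $B_j$ that have some type at a scale $2^{-k}r$ with $k\ge0$ standard. Let $\cF_j(r)$ be the $\sigma$-algebra generated by their standard parts.

By adding a small translation to the parameters, a function that has a type at one scale has a type at all smaller scales. So $\cF_j(r)$ decreases as $r$ increases, and $\cF_j(2r)=\cF_j(r)$. By taking products of nilmanifolds, we see that $\cP_j(r)$ is an algebra. It is closed under composition with continuous functions, and it contains all bounded internal functions that are constant on the cubes of scale $r$. Each $\cF_j(r)$-measurable function bounded by $1$ is therefore an $L^2$ limit of elements of $\cP_j(r)$ with $|F|\le1$.

For bounded internal $f$ on $B_j$ and any scale $r$, define the internal number
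\[ \norm{f}_{M,r}=\sum_I\ \sup_{w,x_0}\Big|\int_If(t)\,w(A_j(t,x_0))\,dt\Big|. \]
The sum is over dyadic cubes $I\subset B_j$ of sidelength $r$. The supremum is over $x_0\in Q$ and nilfunctions $w$ of complexity at most $M$. This is a seminorm dominated by $\norm{f}_1$. If $r$ is infinitesimal, then near-extremizers on the various cubes, multiplied by unimodular constants, assemble into an element of $\cP_j(r)$. Hence
\begin{equation}\label{perp}
\E(f\,|\,\cF_j(r))=0\ \Longrightarrow\ \norm{f}_{M,r}\approx0.
\end{equation}

\begin{proposition}\label{prop:local}
For each $\delta>0$ there exists $M$ with the following property for every infinitesimal scale $r$. If each $f_j$ is $\cF_j(r)$-measurable and bounded by $1$, and if $|\Lambda(\bff)|\ge\delta$, then $\norm{f_j}_{M,r}\ge1/M$ for every $j$.
\end{proposition}

\begin{proof}
Take $j=1$. Our constants will depend only on $\delta$, $\eta$, and the web. So by \eqref{trivial} we may assume that $f_i\in\cP_i(r)$ for all $i$. Since $\eta$ is continuous, there is an internal set of points $x_0\in\operatorname{supp}\eta$, of measure at least $c$, for which
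\[ \Big|\int_P\prod_if_i\big(\varphi_i(x_0+rx)\big)\,dx\Big|\ge c. \]
Fix such a point. The set $\varphi_1(x_0+rP)$ meets at most $C$ dyadic cubes of sidelength $r$. For one of them, $I$, the inequality persists with a smaller $c$ when $f_1$ is replaced by $f_1\one_I$.

The functions $t\mapsto f_i(\varphi_i(x_0)+rt)$ are given by waves on each of finitely many pieces of $P_i$, and these waves are defined on all of $P_i$. Using product nilmanifolds and continuous cutoffs, we may replace the functions by waves, with arbitrarily small error in $L^1$.

Apply Lemmas~\ref{lem:joint} and~\ref{lem:micro}, and then Proposition~\ref{prop:model} with $\mathcal L=\{(d\varphi_i(x))_{i\in J}:x\in Q\}$. The steps and degrees are bounded in terms of the web alone. We conclude that the rescaled function $f_1\one_I$ correlates with $\chi(t,g_1(t)\Gamma_1)$ for an $M$-structured $\chi$. It therefore correlates with a nilfunction of $(t,\log g_1(t))$ of complexity at most $M$. Both arguments are linear in $A_1(\varphi_1(x_0)+rt,x_0)$. Thus $I$ contributes at least $c|I|$ to $\norm{f_1}_{M,r}$.

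The cubes that contribute this much form an internal family. For each of our points $x_0$, the point $\varphi_1(x_0)$ lies within $Cr$ of one of them. Their total measure is therefore bounded below.
\end{proof}

\section{Passage through the scales}\label{sec:scales}

The next lemma says that at least three factors must be unstructured at scale $r$ for their unstructured parts to interact.

\begin{lemma}\label{lem:two}
Let $r$ be infinitesimal, and let all $f_j$ be bounded. Suppose that $\E(f_1\,|\,\cF_1(r))=0$ and that $f_j$ is $\cF_j(r)$-measurable for $j\ge3$. Then $\Lambda(\bff)=0$, whatever $f_2$ may be. The same holds with the indices permuted.
\end{lemma}

\begin{proof}
By approximation, and after dividing $r$ by a standard power of $2$, assume that each $f_j$ with $j\ge3$ has a type at scale $r$. Use analytic coordinates $(t,z)$ in which $\varphi_1=t$ and $\varphi_2$ depends only on $z$. Then
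\[ \Lambda(\bff)\approx\int f_2(\varphi_2(z))\int f_1(t)W(t,z)\,dt\,dz,\qquad W=\tilde\eta\prod_{j\ge3}(f_j\circ\varphi_j), \]
where $\tilde\eta$ is standard and continuous.

Fix a standard $k$, and let $I$ range over dyadic cubes of sidelength $2^{-k}r$. Define $W'(t,z)$ for $t\in I$ as follows. If each $\varphi_j(I,z)$ with $j\ge3$ lies in a single dyadic cube of sidelength $r$, take $W$ with $\tilde\eta$ frozen at $(t_I,z)$. Otherwise take $0$. The second case occurs only where some $\varphi_j$ is within $C2^{-k}r$ of the boundary of such a cube. So $\norm{W-W'}_1\le C2^{-k}$.

For every $z$ we have $W'(\cdot,z)\in\cP_1(r)$. Indeed, the composition of an analytic family with $\varphi_j(\cdot,z)$ is an analytic family, in which $z$ and the centers of the cubes are additional parameters. So $\int f_1(t)W'(t,z)\,dt\approx0$ for every $z$. Hence $|\Lambda(\bff)|\le C2^{-k}$ for all $k$.
\end{proof}

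We use the overspill principle in the following form. Let $\cI$ be a nonempty set of scales, closed under doubling, all smaller than a scale $r_1$. \emph{An internal property that holds throughout $\cI$ also holds for some scale $r\le r_1$ outside $\cI$.} Indeed, there is a largest scale $r\le r_1$ with the property, and it cannot belong to $\cI$.

\begin{proposition}\label{prop:constant}
Let $|f_j|\le1$, and put $f_j^r=\E(f_j\,|\,\cF_j(r))$. Then $\Lambda(\bff^r)=\Lambda(\bff)$ for every infinitesimal scale $r$.
\end{proposition}

\begin{proof}
Termwise approximation by step functions shows that $\bff^r=\bff$ for some infinitesimal $r$. So we must show that $\Lambda(\bff^r)$ is independent of $r$. The energy $E(r)=\sum_j\norm{f_j^r}_2^2$ is a nonincreasing function with standard real values, and
\[ \sum_j\norm{f_j^r-f_j^{r'}}_2^2=|E(r)-E(r')|. \]
For $r'<r$, expand $\Lambda(\bff^{r'})$ by writing $f_j^{r'}=f_j^r+(f_j^{r'}-f_j^r)$. By Lemma~\ref{lem:two}, all terms containing exactly one or two differences vanish. By \eqref{trivial},
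\begin{equation}\label{cubic}
|\Lambda(\bff^r)-\Lambda(\bff^{r'})|\le C|E(r)-E(r')|^{3/2}.
\end{equation}

Let $\Sigma\subset\R$ be the closure of the range of $E$. The correspondence $E(r)\mapsto\bff^r$ is well defined, and extends to a continuous mapping $s\mapsto\bff(s)$ from $\Sigma$ to $L^2$. By \eqref{cubic}, $s\mapsto\Lambda(\bff(s))$ is H\"older continuous of order $3/2$ on $\Sigma$. We claim that it takes equal values at the endpoints of each bounded component $(\alpha,\beta)$ of $\R\setminus\Sigma$. Granting this, extend it by constants across these intervals. The result is H\"older continuous of order $3/2$ on an interval, hence is constant.

To prove the claim, let $\cI$ be the set of infinitesimal scales with $E(r)\ge\beta$, and $\cI'$ the set of those with $E(r)\le\alpha$. Both sets are nonempty and closed under doubling, and together they exhaust the infinitesimal scales. The tuples $\bff(\beta)$ and $\bff(\alpha)$ are the limits of $\bff^r$ as $r$ increases in $\cI$ and as $r$ decreases in $\cI'$, respectively. Therefore both are $\cF(r)$-measurable for every $r\in\cI$, and both have conditional expectation $\bff^r$ for every $r\in\cI'$.

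Suppose that $\Lambda(\bff(\beta))\ne\Lambda(\bff(\alpha))$. By telescoping, $\Lambda$ is nonzero on a tuple with one entry $u=\frac12(f_j(\beta)-f_j(\alpha))$, whose other entries are taken from $\bff(\alpha)$ and $\bff(\beta)$. Proposition~\ref{prop:local} gives a single $M$ such that
\[ \norm{u}_{M,r}\ge1/M\quad\text{for all }r\in\cI. \]
For a fixed internal representative of $u$, this inequality is an internal property of $r$. By overspill, with $r_1\in\cI'$, it holds for some $r\in\cI'$. But then $\E(u\,|\,\cF_j(r))=0$, which contradicts \eqref{perp}.
\end{proof}

Let $\cW_j$ be the $\sigma$-algebra generated by the standard parts of all waves on $B_j$.

\begin{corollary}\label{cor:waves}
$\Lambda(\bff)$ is unchanged when each $f_j$ is replaced by $\E(f_j\,|\,\cW_j)$.
\end{corollary}

\begin{proof}
By multilinearity, it suffices to show that if $|f_i|\le1$ and $\Lambda(\bff)\ne0$, then $\E(f_j\,|\,\cW_j)\ne0$. Propositions~\ref{prop:constant} and~\ref{prop:local}, together with \eqref{perp}, give $M$ such that $\norm{f_j}_{M,r}\ge1/(2M)$ for all infinitesimal $r$. By overspill this holds for a standard $r$. Hence $f_j$ has noninfinitesimal correlation, on some standard cube, with a wave $w(A_j(t,x_0))$.
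\end{proof}

\section{Completion of proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\Omega$ be the interior of $Q$. The sequences $f_j^\nu$ define internal functions $f_j$. Choose waves $f'_j$ within $\eps$ of $\E(f_j\,|\,\cW_j)$ in $L^2$. Apply Lemmas~\ref{lem:joint} and~\ref{lem:macro} to them. We obtain a reduced nilpotent web and an internal resonance $g$ that is irrational in $H$.

Let $F_j$ and $F_j'$ be the profiles of $f_j$ and $f_j'$ along $g_j$. Then $\norm{F_j-F_j'}_2\le\eps$, since $f_j$ and $\E(f_j\,|\,\cW_j)$ have the same profile. By Corollary~\ref{cor:waves}, \eqref{trivial}, and \eqref{joint},
\[ \Big|\Lambda_\eta(\bff)^\circ-\int\eta(x)\int_Y\prod_jF_j(\varphi_j(x),y_j)\,dy\,dx\Big|\le C\eps\norm{\eta}_\infty \]
for all $\eta\in C_c(\Omega)$. Together with Lemma~\ref{lem:equi}, this gives (a), (b), and (c) for limits along the ultrafilter, with $C\eps$ in place of $\eps$. Countably many test functions suffice, so the same limits are attained along a subsequence.
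\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
By approximation in $L^1$ and a partition of unity, assume that $\eta\in C_c(\Omega)$, with $\Omega$ as in Theorem~\ref{thm:structure}. Enumerate the test data on $\Omega$ whose balls have rational centers and radii and whose functions belong to fixed countable dense sets.

If the first assertion fails, then for each $\nu$ there is a tuple $\bff^\nu$, bounded by $1$, with $|\Lambda_\eta(\bff^\nu)|\ge\delta$, such that the integral in \eqref{correlation} is smaller than $1/\nu$ for the first $\nu$ data and all resonances. Apply Theorem~\ref{thm:structure} with $\eps\norm{\eta}_\infty<\delta$. By (b), $F_1=0$. This contradicts (c).

For the converse, choose $\eta\in L^1(\Omega)$ whose pushforward under $\varphi_1$ is $\one_B$. The integral in \eqref{correlation} equals $\int\eta\,(f_1\circ\varphi_1)\,F((g_1\circ\varphi_1)\Gamma_1)$. By Lemma~\ref{lem:products}, the last factor is uniformly close to a finite sum of products $\prod_{j\ge2}F_j(g_j\circ\varphi_j)$, with the functions $F_j$ independent of the resonance. One term of this sum gives a large value of $\Lambda_\eta$.
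\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
If $\psi=\sum_jh_j\circ\varphi_j$ on an open set, then the functions $f_j=e(-\lambda h_j)$ show that there is no decay for suitable $\eta$ supported there.

Let $\psi$ be nondegenerate. The conclusion need only be proved near almost every point, so in the scalar case we may merge dependent mappings. Put $\varphi_0=\psi$. Each pair $(\psi,\varphi_j)$ is a submersion somewhere, since otherwise $\psi$ would locally be a function of $\varphi_j$. So $(\varphi_0,\dots,\varphi_n)$ is a web. We may assume that $\eta\in C_c(\Omega)$, with $\Omega$ given by Theorem~\ref{thm:structure} for this web.

Suppose that $|S_{\lambda_\nu}(\bff^\nu)|\ge\delta$ and $|\lambda_\nu|\to\infty$. Apply that theorem with $f_0^\nu(t)=e(\lambda_\nu t)$ and $\eps$ small. By (c), $F_0$ is not identically zero over some closed interval $B\subset\psi(\Omega)$. The internal mapping $g_0$ is tame on $B$, because its coordinates lie in the finite-dimensional space $\cA_0(\Omega)$. It is irrational by (a).

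By (b) and Lemma~\ref{lem:equi}, the mapping $t\mapsto(\lambda t,g_0(t))$ into $\R\times G_0$ is not irrational. So $k\lambda+(\theta\circ g_0)'$ is bounded for some integer $k$ and horizontal character $\theta$, not both zero. Since $g_0$ is irrational, $k\ne0$. Dividing by $k\lambda$, we find that the constant $1$ is a uniform limit on $B$ of derivatives of elements of $\cA_0(\Omega)$. That space is finite-dimensional and contains the constants, so it contains the function $t$. Thus $\psi+\sum_jh_j\circ\varphi_j\equiv0$ on $\Omega$ for some analytic $h_j$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sublevel}]
We use the standard deduction recorded in \cite{sublevel}. Let $\rho(\lambda)$ be the supremum in Theorem~\ref{thm:decay} for $\eta=\one_K$, and choose a Schwartz function $\zeta\ge\one_{[-1,1]}$. By Fourier inversion, the measure in question is at most $\int|\widehat\zeta(s)|\,\rho(s/\eps)\,ds$. This tends to $0$ by dominated convergence.
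\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
If (i) holds, then $g_1$ is constant in every resonance. So \eqref{correlation} forces $|\int_Bf_1|\ge c$ for one of finitely many balls $B$, and (ii) follows. If (i) fails, then Example~\ref{ex:abelian} violates (ii).
\end{proof}

\section{Remarks and questions}\label{sec:remarks}

\noindent(1)\ We verify the last assertion of Example~\ref{ex:bol}. There $f_j=F(g_j\Gamma_j)$, where
\[ F(a,b,c)=e\big(c+\tfrac12ab-a\lfloor b\rfloor+k_ja\big) \]
is piecewise continuous on the Heisenberg nilmanifold and has a nontrivial central character. Let $\lambda$ be unbounded, let $h\in\cA_j(\Omega)$ be internal, and apply Lemma~\ref{lem:factor} to $(g_j,h)$. Since $g_j$ is irrational, the resulting subgroup of $G_j\times\R$ projects onto $G_j$. Its commutator subgroup is therefore the center of $G_j$. By Lemma~\ref{lem:equi}, $f_j\,e(h)$ has weak limit $0$. Thus nonabelian groups cannot be omitted from Theorem~\ref{thm:inverse}.

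\medskip\noindent(2)\ The argument gives no rate. Where the power bounds of \cite{CLTT}, \cite{triosc}, \cite{quad}, and \cite{KMPWW} apply, they are stronger than the corresponding statements here.

\begin{question}
For which resonant webs is there power decay in Theorem~\ref{thm:decay}?
\end{question}

\noindent(3)\ Transversality is essential to Lemma~\ref{lem:two}, and hence to the exponent $3/2$ in \eqref{cubic}. Two factors that share a variable can interact at every scale without the help of a third.

\begin{question}
Does Theorem~\ref{thm:decay} hold for vector-valued analytic mappings that are not pairwise transverse?
\end{question}

\end{document}
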